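# Classical dynamical r-matrices with spectral parameter: the classification theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin Calogero-Moser systems are built from solutions of the classical dynamical Yang-Baxter equation with spectral parameter. These solutions have been classified when there is no dynamical variable, and when the dynamical variable runs over a Cartan subalgebra. We classify them for every complex simple Lie algebra $\mathfrak g$ and every subalgebra which is reductive in $\mathfrak g$. Each solution is rational, trigonometric or elliptic. The trigonometric solutions come from generalized Belavin-Drinfeld triples of affine Dynkin diagrams, and the elliptic ones from commuting pairs of automorphisms of $\mathfrak g$.

## 1. Introduction

In [LX], a spin Calogero-Moser system is attached to a classical dynamical r-matrix with spectral parameter, and in [L] the equations of motion are integrated by factorization in a loop groupoid. The analysis in [L] has a rational, a trigonometric and an elliptic part. In each part one starts from an explicit r-matrix and finds that a certain ideal $\mathcal I^-$ consists of loops with prescribed analytic behaviour. Behind this lies a basic question: what are all the r-matrices to which such a construction applies?

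The classical dynamical Yang-Baxter equation (CDYBE), introduced in [F], depends on a simple Lie algebra $\mathfrak g$ and a subalgebra $\mathfrak l$. For $\mathfrak l=0$ the answer is the theorem of Belavin and Drinfeld [BD]. The case of a Cartan subalgebra was treated by Etingof and Varchenko [EV]. For intermediate subalgebras, Schiffmann [S] classified the solutions *without* spectral parameter, and solutions with spectral parameter were constructed in [ES1] and [FP]. To our knowledge, it has remained open whether there are others.

Our purpose is to settle this question for all subalgebras $\mathfrak l$ which are reductive in $\mathfrak g$. The problem reduces to the case where $\mathfrak l$ is toral, that is, abelian and consisting of semisimple elements. We prove (Theorem 6.1.1) that every solution with a Casimir pole is then locally equivalent to a solution of exactly one of the following types:

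(a) a rational solution (3.1.1), given by a Lagrangian subalgebra of $\mathfrak g((z^{-1}))$;

(b) a trigonometric solution (4.1.4), given by an isometry between two proper subdiagrams of an affine Dynkin diagram and a tensor $r_0$ which satisfies a linear equation;

(c) an elliptic solution (5.1.1), given by two commuting automorphisms of $\mathfrak g$ whose common fixed subalgebra is $\mathfrak l$.

Conversely, all of these are solutions. The lists (b) and (c) are explicit, and (b) is attained at generic values of the dynamical variable. As in the case $\mathfrak l=0$, the rational solutions can be parametrized but not enumerated. Even for a Cartan subalgebra, (b) contains solutions which are not equivalent to any trigonometric r-matrix used in [L] (Remark 6.1.2).

Our approach reverses the order of the argument in [L]. We show that one fibre of $\mathcal I^-$ determines the r-matrix up to equivalence. We then show, without a formula for the r-matrix, that this fibre consists of sections of a bundle of Lie algebras on a curve on which $dz$ has no zeros. There are three kinds of such curves, and we classify the bundles on each.

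The paper is organized as follows. Section 2 contains the general theory. Sections 3, 4 and 5 treat the rational, trigonometric and elliptic cases. In Section 6 we state the classification, pass to non-abelian $\mathfrak l$, and return to the spin Calogero-Moser systems.

We close with the sources of the methods. The link between dynamical r-matrices and Lagrangian subalgebras goes back to [Lu] and [LiuX]. Gauge transformations, and the idea that an initial value determines a solution, come from [ES2]. For $\mathfrak l=0$, the passage from a Lagrangian subalgebra to a curve is due to Cherednik [Ch], Burban and Galinat [BG] and Abedin [Ab], and Section 2.3 adapts their argument. Orders in loop algebras were used for this purpose by Stolin [St]. The first step in Section 4.2 is a form of the results of Karolinsky [Kar] and Delorme [D]. The formulas in (b) and (c) are essentially those of [ES1] and [FP], and the new assertion is that the list is complete.

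## 2. Dynamical r-matrices and Lagrangian subalgebras of the loop algebra

### 2.1. The equation and its operator form

Let $\mathfrak g$ be a complex simple Lie algebra with Killing form $(\cdot,\cdot)$ and Casimir element $\Omega$. Except in Section 6.2, $\mathfrak l$ is a toral subalgebra. We fix a basis $x_1,\dots,x_n$ of $\mathfrak l$, write $q_i$ for the corresponding coordinates on $\mathfrak l^*$, and put $\partial_i=\partial/\partial q_i$. Let $U\subset\mathfrak l^*$ be open and connected.

**Definition 2.1.1.** A *dynamical r-matrix* for $(\mathfrak g,\mathfrak l)$ is a $\mathfrak g\otimes\mathfrak g$-valued function
$$r(q;z,w)=\frac{\Omega}{z-w}+\rho(q;z,w),\tag{2.1.1}$$
with $\rho$ holomorphic near $U\times\{(0,0)\}$, such that
$$r(q;z,w)=-r^{21}(q;w,z),\qquad [x\otimes1+1\otimes x,r]=0\quad(x\in\mathfrak l),\tag{2.1.2}$$
$$\sum_i\big(x_i^{(1)}\partial_ir^{23}+x_i^{(2)}\partial_ir^{31}+x_i^{(3)}\partial_ir^{12}\big)+[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=0.\tag{2.1.3}$$
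Here $r^{ab}$ is evaluated at $(q;z_a,z_b)$.

The r-matrices of [EV] and [L] with coupling constant $1$ are those which depend only on $z-w$.

Let $L\mathfrak g$ and $L^+\mathfrak g$ be the algebras of meromorphic and holomorphic germs at $z=0$, with the pairing $\langle X,Y\rangle=\operatorname{Res}_0(X,Y)\,dz$. We take orthogonal complements in $\mathfrak g((z))$, and call a subspace Lagrangian if it equals its complement.

For $y\in\mathfrak g$ let $r_y$ be the contraction of $r$ with $y$ in the second factor. Let $C_q$ be the span of the Taylor coefficients of the functions $r_y(q;z,w)$ with respect to $w$. These coefficients have the form $yz^{-k-1}+\text{(holomorphic)}$. Hence $L\mathfrak g=C_q\oplus L^+\mathfrak g$, and $C_q$ determines $r(q)$. The first condition in (2.1.2) says that $C_q$ is isotropic, and then $C_q$ is Lagrangian. The second says that $[\mathfrak l,C_q]\subset C_q$.

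**Lemma 2.1.2.** *Suppose $C_q$ is isotropic. Then (2.1.3) holds if and only if*
$$\langle X,[Y,Z]\rangle+\sum_i\big(\langle X,x_i\rangle\langle Y,\partial_iZ\rangle+\langle Y,x_i\rangle\langle Z,\partial_iX\rangle+\langle Z,x_i\rangle\langle X,\partial_iY\rangle\big)=0\tag{2.1.4}$$
*for all holomorphic sections $X,Y,Z$ of the family $C_q$. This expression is skew-symmetric and linear over functions of $q$.*

*Proof.* By skew-symmetry of $r$ and invariance of $\Omega$, the left side of (2.1.3) has no poles on the diagonals. So it vanishes exactly when its pairings with all $X\otimes Y\otimes Z$ vanish. For $|w|<|z|$ we have $r=\sum c_a\otimes k_a$, where $k_a$ is a monomial basis of $\mathfrak g[z]$ and $c_a$ is the dual basis of $C_q$. In the region $|z_1|>|z_2|>|z_3|$ the three commutators are
$$\sum[c_a,c_b]\otimes k_a\otimes k_b,\qquad\sum c_a\otimes[k_a,c_b]\otimes k_b,\qquad\sum c_a\otimes c_b\otimes[k_a,k_b].$$
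The first gives $\langle X,[Y,Z]\rangle$. The other two give zero, since $\langle c_a,X\rangle=0$. Also $\langle\partial_ir,Y\otimes Z\rangle=\langle Y,\partial_iZ\rangle$. The last assertion follows from isotropy. $\square$

The fibre of the ideal $\mathcal I^-$ of [L] is, in the present setting,
$$W_q=(C_q\cap\mathfrak l^\perp)\oplus\mathfrak l.$$

**Proposition 2.1.3.** *For a dynamical r-matrix, $W_q$ is a Lagrangian subalgebra with $W_q\cap L^+\mathfrak g=\mathfrak l$. It contains an element with leading term $yz^{-k}$ for every nonzero $y\in\mathfrak g$ and every $k\ge2$.*

*Proof.* We have $W_q^\perp=(C_q+\mathfrak l)\cap\mathfrak l^\perp=W_q$. The form $\langle X,[Y,Z]\rangle$ vanishes on $C_q\cap\mathfrak l^\perp$ by (2.1.4). It also vanishes on triples from $W_q$ with an entry in $\mathfrak l$, because $[\mathfrak l,W_q]\subset W_q$. Hence $[W_q,W_q]\subset W_q^\perp=W_q$. The other assertions are clear. $\square$

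To construct solutions we use a converse. Choose $\tilde x_1,\dots,\tilde x_n$ in an abelian subalgebra containing $\mathfrak l$, with $(\tilde x_j,x_i)=\delta_{ij}$, and put $\tilde q=\sum q_j\tilde x_j$. Let $c(z)=z^{-1}+O(z)$ be an odd germ, and let $\mathfrak a$ be the span of the loops $a_j=c(z)\tilde x_j$. Then $\mathfrak a$ is abelian and isotropic, commutes with $\mathfrak l$, and pairs perfectly with $\mathfrak l$.

**Proposition 2.1.4.** *Let $r$ be skew-symmetric and of the form (2.1.1). Suppose there are isotropic subalgebras $\mathcal W_q\supset\mathfrak l$ of $L\mathfrak g$ such that*

*(a) $\mathfrak a\subset C_q\subset\mathcal W_q+\mathfrak a$;*

*(b) $\partial_jZ-[a_j,Z]\in\mathcal W_q$ for every holomorphic section $Z$ of $C_q\cap\mathfrak l^\perp$.*

*Then $r$ is a dynamical r-matrix and $W_q=\mathcal W_q$.*

*Proof.* By (a), $C_q=(C_q\cap\mathfrak l^\perp)\oplus\mathfrak a$ and $W_q\subset\mathcal W_q$. Equality holds because $W_q$ is Lagrangian. Thus $C_q\cap\mathfrak l^\perp=\mathcal W_q\cap\mathfrak a^\perp$, and this space is stable under $\mathfrak l$. So (2.1.2) holds.

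We check (2.1.4) when each argument lies in $C_q\cap\mathfrak l^\perp$ or is one of the $a_j$. If no $a_j$ occurs, it holds because $\mathcal W_q$ is an isotropic subalgebra. If only $X=a_j$ occurs, the left side is $\langle Y,\partial_jZ-[a_j,Z]\rangle=0$. If two or three occur, every term vanishes, since the $a_j$ commute, are orthogonal to $C_q$, and do not depend on $q$. $\square$

### 2.2. Gauge transformations and rigidity

Let $\mathfrak g^{\mathfrak l}$ be the centralizer of $\mathfrak l$, and $G^{\mathfrak l}\subset\operatorname{Aut}\mathfrak g$ the corresponding connected group. For a holomorphic germ $k(q,z)\in G^{\mathfrak l}$ define $A_i(q,z)\in\mathfrak g^{\mathfrak l}$ by $\operatorname{ad}A_i=(\partial_ik)k^{-1}$, and put
$$r^k=\big(k(z)\otimes k(w)\big)r+\sum_i\big(A_i(z)\otimes x_i-x_i\otimes A_i(w)\big).\tag{2.2.1}$$
This is again a dynamical r-matrix. Indeed, the terms of (2.1.3) which contain both $A$ and $r$ cancel by $\mathfrak l$-invariance. The terms containing only $A$ cancel because $\partial_iA_j-\partial_jA_i=[A_i,A_j]$. The Lagrangian subalgebra of $r^k$ is $k(q,\cdot)W_q$.

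**Definition 2.2.1.** Two germs of dynamical r-matrices are *equivalent* if they are related by a sequence of gauge transformations (2.2.1), automorphisms of $\mathfrak g$, translations of $q$, and rescalings $r\mapsto a\,r(aq;az,aw)$ with $a\in\mathbb C^*$.

**Theorem 2.2.2.** *Let $r,r'$ be dynamical r-matrices for $(\mathfrak g,\mathfrak l)$ and $(\mathfrak g,\mathfrak l')$. Suppose a $\mathbb C[[z]]$-linear automorphism $\varphi$ of $\mathfrak g[[z]]$ maps $W_{q^0}$ onto $W'_{q^1}$. Then the germ of $r$ at $q^0$ is equivalent to the germ of $r'$ at $q^1$.*

*Proof.* The space $W_{q^0}$ contains a basis of $\mathfrak g((z))$ over $\mathbb C((z))$. This basis and its image are convergent, so $\varphi$ is convergent. Moreover $\varphi$ maps $\mathfrak l$ onto the space of constant loops $\mathfrak l'$, so $\varphi(0)^{-1}\varphi(z)\in G^{\mathfrak l}$. We may therefore assume that $\mathfrak l=\mathfrak l'$, $q^0=q^1=0$ and $W_0=W'_0$.

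The Killing form is nondegenerate on the centre of the Levi subalgebra $\mathfrak g^{\mathfrak l}$, so we can choose the $\tilde x_j$ in this centre. Put $b_j(q,z)=\rho_{\tilde x_j}(q;z,0)\in\mathfrak g^{\mathfrak l}$. Under (2.2.1),
$$b_j\mapsto kb_j+A_j-\sum_i\big(A_i(q,0),\tilde x_j\big)x_i.\tag{2.2.2}$$
We claim that a gauge transformation with $k(0,z)=1$ achieves
$$\sum_jq_jb_j=0.\tag{2.2.3}$$

Write $b_j=b_j'+\sum_i\omega_{ij}(q)x_i$, where $b_j'(q,0)$ is orthogonal to all the $\tilde x_i$. The matrix $\omega_{ij}$ is skew-symmetric, and we regard it as a 2-form $\omega$. Let $E=\sum q_j\partial_j$, and solve
$$k^{-1}Ek=-\operatorname{ad}\sum_jq_jb_j',\qquad k(0,z)=1,$$
by integration along rays. The elements of $\mathfrak g^{\mathfrak l}$ orthogonal to the $\tilde x_i$ form an ideal, and $k(q,0)$ lies in the corresponding group. So the last term of (2.2.2) vanishes, and after this transformation $\sum q_jb_j'=0$. Next, $k=\exp\operatorname{ad}\sum f_i(q)x_i$ preserves $b_j'$ and changes $\omega$ by an arbitrary exact form. By the homotopy formula of the Poincaré lemma, we can arrange that $\iota_E\omega=0$. This proves the claim.

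Put both $r$ and $r'$ in the gauge (2.2.3). Then $b_j(0,z)=0$, so $C_0$ contains the span $\mathfrak a$ of the $\tilde x_j/z$. Hence $C_0=(W_0\cap\mathfrak a^\perp)\oplus\mathfrak a=C_0'$, that is, $r(0)=r'(0)$.

Suppose that $r-r'\neq0$, and let $\delta$ be its lowest homogeneous term in $q$, of degree $d\ge1$. We view $\delta$ as an element of the completed exterior square of $L^+\mathfrak g$. Let $\iota_j$ be contraction with the functional $X\mapsto(X(0),\tilde x_j)$, and set
$$D=\sum_ix_i\wedge\partial_i,\qquad\iota=\sum_jq_j\iota_j.$$
The part of degree $d-1$ of (2.1.3) gives $D\delta=0$, and (2.2.3) gives $\iota\delta=0$. But $D\iota+\iota D=E+\sum x_j\wedge\iota_j$. On 2-tensors of degree $d$ this operator is diagonalizable, with eigenvalues among $d,d+1,d+2$. Hence $\delta=0$, a contradiction. $\square$

### 2.3. The curve of a dynamical r-matrix

**Theorem 2.3.1.** *Let $W=W_q$ for a dynamical r-matrix.*

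*(a) The functions $(X,Y)$ with $X,Y\in W$ generate the function field of a smooth projective curve $\Sigma$, and $z$ is a formal parameter at a point $o\in\Sigma$. The form $dz$ is a rational differential without zeros. Thus the complement $\Sigma^\circ$ of its poles is $\mathbb C/\Lambda$, with uniformizing coordinate $z$, where $\Lambda$ is a discrete subgroup of rank $0$, $1$ or $2$.*

*(b) There is an étale locally trivial bundle $\mathcal A$ of Lie algebras on $\Sigma^\circ$, whose completion at $o$ is $\mathfrak g[[z]]$, with the following property. Let $\mathfrak D$ be the product of the completions of its generic fibre at the poles of $dz$. Write $\bar f\in\mathfrak D$ for the expansion of a section $f$, and give $\mathfrak D$ the form $\langle f,g\rangle=-\sum\operatorname{Res}(f,g)\,dz$, summed over these poles. Then*
$$W=W(\mathfrak w):=\{f\in\Gamma(\Sigma^\circ\setminus o,\mathcal A):\bar f\in\mathfrak w\}$$
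*for a Lagrangian subalgebra $\mathfrak w\subset\mathfrak D$. Moreover $\mathfrak o^\perp\subset\mathfrak w\subset\mathfrak o$ for a lattice $\mathfrak o$ which is a subalgebra.*

*Proof.* Let $O=\{f\in\mathbb C((z)):fW\subset W\}$. The operators $\operatorname{ad}\mathfrak g$ generate $\operatorname{End}\mathfrak g$, and a matrix algebra has a nonzero multilinear central polynomial [Ra]. So there is a multilinear expression $P(\operatorname{ad}y_1,\dots,\operatorname{ad}y_m)$ which is always scalar and not always zero. For arguments in $W$ its value belongs to $O$. By Proposition 2.1.3, $O$ therefore contains elements of every pole order $\ge2m$. Also $O\cap z\mathbb C[[z]]=0$, because $W\cap\mathfrak g[[z]]$ is finite-dimensional.

Take $f\in O$ with a pole of order $e>0$. Filtering by pole order, we see that $O$ and $W$ are finitely generated over $\mathbb C[f]$, of ranks $e$ and $e\dim\mathfrak g$. So the fraction field $\mathbb K$ of $O$ is the function field of a curve $\Sigma$, the order in $z$ defines a point $o$, and $o$ is the only pole of $f$. The normalization of $O$ is $\tilde O=\Gamma(\Sigma\setminus o,\mathcal O)$.

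The module $\tilde W=\tilde OW$ is a Lie algebra, projective of rank $\dim\mathfrak g$ over $\tilde O$, and it spans $\mathfrak g((z))$ over $\mathbb C((z))$. Hence its Killing form is $(\cdot,\cdot)$, and $(\tilde W,\tilde W)\subset\tilde O$.

We use Serre duality in the following form: for a vector bundle $\mathcal E$ on $\Sigma\setminus o$, the annihilator of $\Gamma(\mathcal E)$ under the residue pairing at $o$ is $\Gamma(\mathcal E^*\otimes K_\Sigma)$. Let $\mathfrak c$ be the conductor of $O$. Since $\mathfrak c\tilde W\subset W$, the nonzero ideal spanned by $(\mathfrak c\tilde W,\mathfrak c\tilde W)$ is annihilated by $dz$. So $dz$ is a rational differential, and $(W,W)$ generates $\mathbb K$. Applying duality again,
$$\tilde W^\perp=\{Y\in\mathbb KW:(Y,\tilde W)\,dz\text{ is regular on }\Sigma\setminus o\},\qquad\tilde W^\perp\subset W\subset\tilde W.$$

If $dz$ vanished at a point with local parameter $t$, then $t^{-1}\tilde W\subset\tilde W^\perp\subset\tilde W$ there, which is impossible. So either $\Sigma$ is elliptic and $dz$ is holomorphic, or $\Sigma=\mathbb P^1$ and $dz$ has two simple poles or one double pole. This proves (a).

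At a point of $\Sigma^\circ\setminus o$ we have $\tilde W\subset\tilde W^\perp$. The two modules thus agree there, and the Killing form is nondegenerate on the fibre. Gluing $\tilde W$ to $\mathfrak g[[z]]$ gives a bundle $\mathcal A$ with semisimple fibres. It is étale locally trivial by the rigidity of semisimple Lie algebras. Let $\mathfrak o$ and $\mathfrak w$ be the closures of $\tilde W$ and $W$ in $\mathfrak D$. Then $\tilde W/\tilde W^\perp=\mathfrak o/\mathfrak o^\perp$, and the forms agree by the residue theorem. The subspace $W/\tilde W^\perp$ is Lagrangian, and (b) follows. $\square$

We call $r$ *rational*, *trigonometric* or *elliptic* at $q$ according as $\Lambda$ has rank $0$, $1$ or $2$. This is invariant under equivalence. We shall repeatedly use the fact that
$$\mathfrak l=\{f\in\Gamma(\Sigma^\circ,\mathcal A):\bar f\in\mathfrak w\}\quad\text{contains no nonzero nilpotent element.}\tag{2.3.1}$$

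### 2.4. Solutions attached to a curve of genus zero

In the rational case we put
$$\mathfrak L=\mathfrak g[z],\quad\mathfrak D=\mathfrak g((z^{-1})),\quad\mathfrak w_{st}=z^{-1}\mathfrak g[[z^{-1}]],\quad c=\frac1z,\quad r_{st}=\frac{\Omega}{z-w},$$
and let $\mathfrak h$ be a Cartan subalgebra.

In the trigonometric case we fix a diagram automorphism of $\mathfrak g$ and use the principal realization of the corresponding twisted loop algebra [K, Ch. 8]:
$$\mathfrak L=\bigoplus_{j\in\mathbb Z}\mathfrak g_j\,e^{jz/h}=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+.$$
Here $\mathfrak g=\bigoplus_{j\in\mathbb Z/h}\mathfrak g_j$ is the Coxeter grading, $\mathfrak h=\mathfrak g_0$ is abelian, and the simple root vectors have degree $j=1$. This is a Lie algebra over $\mathbb C[u^{\pm1}]$, where $u=e^z$. Let $\mathfrak L_0,\mathfrak L_\infty$ be its completions at $u=0,\infty$, and let $B(f,g)$ be the constant term of $(f,g)$. Then $\mathfrak D=\mathfrak L_0\times\mathfrak L_\infty$ carries the form $(-B)\oplus B$. Let $\Omega_j$ be the component of $\Omega$ in $\mathfrak g_j\otimes\mathfrak g_{-j}$, and put
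$$c=\tfrac12\coth\tfrac z2,\qquad r_{st}=\frac{\Omega_0}{2}+\sum_{j=0}^{h-1}\frac{e^{j(z-w)/h}}{e^{z-w}-1}\,\Omega_j.$$
Let $\mathfrak w_{st}$ be the closure of $(\mathfrak n^+\times\mathfrak n^-)\oplus\{(-y,y):y\in\mathfrak h\}$.

In both cases $\mathfrak D=\mathfrak L\oplus\mathfrak w_{st}$ is a sum of Lagrangian subspaces, and the expansions of $(r_{st})_y(\cdot,w)$ lie in $\mathfrak w_{st}$. We identify $\mathfrak a$ with its image in $\mathfrak D$.

**Proposition 2.4.1.** *Let $\mathfrak w\subset\mathfrak D$ be a Lagrangian subalgebra which contains a lattice, and suppose that $\mathfrak l=\mathfrak w\cap\mathfrak L$ lies in $\mathfrak h$. Choose the $\tilde x_j$ in $\mathfrak h$ and put*
$$\mathfrak w_q=\exp\big(\operatorname{ad}\overline{c\,\tilde q}\,\big)\,\mathfrak w,\qquad\mathfrak w_q^\sharp=(\mathfrak w_q\cap\mathfrak a^\perp)\oplus\mathfrak a.$$
*For small $q$ there is a unique $s(q)\in\Lambda^2\mathfrak L$ such that $r_{\mathfrak w}=r_{st}+s$ has all the expansions of $(r_{\mathfrak w})_y(\cdot,w)$ in $\mathfrak w_q^\sharp$. The function $r_{\mathfrak w}$ is a dynamical r-matrix, and $W_q=W(\mathfrak w_q)$.*

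*Proof.* The spaces $\mathfrak w_q$ and $\mathfrak w_q^\sharp$ lie between a fixed lattice and its orthogonal complement. So we are dealing with holomorphic families in a finite-dimensional Grassmannian. Since $\mathfrak a$ is isotropic and pairs perfectly with $\mathfrak l\subset\mathfrak w_q$, the space $\mathfrak w_q^\sharp$ is Lagrangian.

An element of $\mathfrak w_0^\sharp\cap\mathfrak L$ is orthogonal to $\mathfrak l$, so it lies in $\mathfrak w\cap\mathfrak L\cap\mathfrak a^\perp=0$. Hence $\mathfrak w_q^\sharp$ is complementary to $\mathfrak L$ for small $q$. It is therefore the graph over $\mathfrak w_{st}$ of a skew map of finite rank, $v\mapsto\langle s,1\otimes v\rangle$. If $v$ is the expansion of $(r_{st})_y(\cdot,w)$, then $\langle f,v\rangle=(f(w),y)$ for $f\in\mathfrak L$, by the residue theorem. This proves the first assertion.

Consider the sections $f$ with poles only at $o$ and $\bar f\in\mathfrak w_q^\sharp$. They form a space which contains $C_q$ and meets $L^+\mathfrak g$ trivially, so this space is $C_q$. This gives condition (a) of Proposition 2.1.4 for the isotropic subalgebras $\mathcal W_q=W(\mathfrak w_q)$. Condition (b) follows by differentiating the relation $\bar Z(q)\in\mathfrak w_q$. $\square$

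## 3. The rational r-matrices

### 3.1. The r-matrices and their Lagrangian subalgebras

A *rational datum* is a Lagrangian subalgebra $\mathfrak w\subset\mathfrak g((z^{-1}))$ which contains a lattice, and for which $\mathfrak w\cap\mathfrak g[z]$ is a toral subalgebra $\mathfrak l$ of $\mathfrak g$. Proposition 2.4.1 gives the solution
$$r_{\mathfrak w}(q;z,w)=\frac{\Omega}{z-w}+s(q;z,w).\tag{3.1.1}$$
Modulo a lattice, $\exp(\operatorname{ad}\tilde q/z)$ is polynomial in $q$. So $s$ is a polynomial in $z,w$ whose coefficients are rational functions of $q$.

**Remark 3.1.1.** For $\mathfrak l=0$ this is Stolin's description [St]. It includes the description of all quasi-Frobenius subalgebras of $\mathfrak g$, so one cannot expect an enumeration.

### 3.2. Reduction to normal form

**Theorem 3.2.1.** *If $r$ is rational at $q^0$, then its germ at $q^0$ is equivalent to the germ at $0$ of a solution (3.1.1).*

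*Proof.* Here $\mathcal A$ is a bundle on the affine line. The algebra $\mathfrak l$ acts diagonalizably with constant weights, so it defines an action of a torus on $\mathcal A$. By the rigidity of homomorphisms from tori, the pair $(\mathcal A,\mathfrak l)$ is étale locally isomorphic to the constant pair $(\mathfrak g,\mathfrak l)$. It thus defines a torsor under the centralizer of $\mathfrak l$ in $\operatorname{Aut}\mathfrak g$.

The affine line is simply connected, so this torsor reduces to the connected reductive group $G^{\mathfrak l}$. Such torsors on the complex affine line are trivial [RR]. Hence $\Gamma(\mathcal A)\cong\mathfrak g[z]$, with $\mathfrak l$ consisting of constants. Under this isomorphism $W_{q^0}$ becomes $W(\mathfrak w)$ for a rational datum $\mathfrak w$. Now apply Theorem 2.2.2. $\square$

## 4. The trigonometric r-matrices

### 4.1. The r-matrices and their Lagrangian subalgebras

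For the real roots $\alpha$ of $\mathfrak L$ choose root vectors with $(e_\alpha,e_{-\alpha})=1$, and put $H_\alpha=[e_\alpha,e_{-\alpha}]\in\mathfrak h$. Let $\Gamma_1,\Gamma_2$ be proper subsets of the set of simple roots. They define parahoric subalgebras
$$\mathfrak p_1=\mathfrak m_1\oplus\mathfrak n_1\subset\mathfrak L_0,\qquad\mathfrak p_2=\mathfrak m_2\oplus\mathfrak n_2\subset\mathfrak L_\infty,$$
which contain $\mathfrak n^+$ and $\mathfrak n^-$ respectively. The Levi factors $\mathfrak m_i$ are finite-dimensional, and $\mathfrak n_i=\mathfrak p_i^\perp$. Write $\mathfrak m_i=\mathfrak s_i\oplus\mathfrak z_i$, with $\mathfrak s_i$ semisimple and $\mathfrak z_i$ central.

An isometric isomorphism $\theta:\mathfrak s_1\to\mathfrak s_2$ and a Lagrangian subspace $V\subset\mathfrak z_1\times\mathfrak z_2$ give a Lagrangian subalgebra
$$\mathfrak w(\theta,V)=(\mathfrak n_1\times\mathfrak n_2)\oplus\operatorname{graph}\theta\oplus V.$$
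Modulo $\mathfrak n_1\times\mathfrak n_2$, the expansion of $c\,\tilde q$ is $(-\tilde q/2,\tilde q/2)$. Therefore
$$\mathfrak w(\theta,V)_q=\mathfrak w(\theta_q,V),\qquad\theta_q=e^{\operatorname{ad}\tilde q/2}\,\theta\,e^{\operatorname{ad}\tilde q/2}.\tag{4.1.1}$$

**Definition 4.1.1.** A *trigonometric datum* consists of the algebra $\mathfrak L$, a bijection $\tau:\Gamma_1\to\Gamma_2$ which preserves the products $(H_\alpha,H_\beta)$, a subspace $\mathfrak l\subset\mathfrak h$, dual elements $\tilde x_j\in\mathfrak h$, and a tensor $r_0\in\Lambda^2\mathfrak h$. Viewing $r_0$ as an operator by contraction in the second factor, we require that $r_0\tilde x_j=0$ and
$$H_{\tau\alpha}-H_\alpha\perp\mathfrak l,\qquad r_0(H_{\tau\alpha}-H_\alpha)-\tfrac12(H_\alpha+H_{\tau\alpha})\in\mathfrak l\qquad(\alpha\in\Gamma_1).\tag{4.1.2}$$

Such a datum determines the Lagrangian subspace
$$\mathfrak v=\{(r_0y-\tfrac12y+x,\ r_0y+\tfrac12y+x):x\in\mathfrak l,\ y\in\mathfrak h,\ y\perp\mathfrak l\}\subset\mathfrak h\times\mathfrak h,\tag{4.1.3}$$
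which meets the diagonal in $\mathfrak l$. Condition (4.1.2) says that $\mathfrak v$ contains the pairs $(H_\alpha,H_{\tau\alpha})$. Hence $\mathfrak v$ is the sum of their span and a Lagrangian subspace $V\subset\mathfrak z_1\times\mathfrak z_2$.

We also write $\tau$ for the isomorphism $\mathfrak s_1\to\mathfrak s_2$ given by $e_{\pm\alpha}\mapsto e_{\pm\tau\alpha}$ for $\alpha\in\Gamma_1$, and we define $\tau_q$ by (4.1.1). We regard $\tau_q$ as an operator on $\mathfrak n^+$, equal to zero on the root spaces outside $\mathfrak s_1$. Let $\tau_q^*$ be its adjoint on $\mathfrak n^-$, and put $T_q=\tau_q(1-\tau_q)^{-1}$.

**Proposition 4.1.2.** *The operator $1-\tau_q$ is invertible outside a locally finite union of affine hyperplanes. On this set,*
$$r=r_{st}+r_0-\sum_\alpha\Big((T_qe_\alpha)(z)\otimes e_{-\alpha}(w)-e_{-\alpha}(z)\otimes(T_qe_\alpha)(w)\Big)\tag{4.1.4}$$
*is a dynamical r-matrix with $W_q=W(\mathfrak w(\tau_q,V))$. The sum runs over the positive roots of $\mathfrak s_1$.*

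*Proof.* The determinant of $1-\tau_q$ is a product over the cycles of $\tau$ on the positive roots of $\mathfrak s_1$. The factor of a cycle is $1-\kappa e^{(\tilde q,H)}$, where $\kappa\ne0$ is a constant and $H\neq0$ is the sum of the $H_\beta$ over the cycle. The pair $(H,H)$ lies in $\mathfrak v$, so $H\in\mathfrak l$ and the factor is not constant. This proves the first assertion.

Denote the components in $\mathfrak n^\pm$ and $\mathfrak h$ by superscripts $\pm$ and $0$. A pair $(f_0,f_\infty)$ lies in $\mathfrak w(\tau_q,V)$ if and only if
$$f_\infty^+=\tau_qf_0^+,\qquad f_0^-=\tau_q^*f_\infty^-,\qquad(f_0^0,f_\infty^0)\in\mathfrak v.\tag{4.1.5}$$
So $\mathfrak w(\tau_q,V)\cap\mathfrak L=\mathfrak l$ when $1-\tau_q$ is invertible.

Given $y\in\mathfrak g$ and $w$, let $y_j$ be $e^{j(z-w)/h}$ times the $\mathfrak g_j$-component of $y$, and put $y_\pm=\sum_{\pm j>0}y_j$. The two expansions of $r_y$ are
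$$f_0=-(1-\tau_q)^{-1}y_++T_q^*y_-+(r_0-\tfrac12)y_0,$$
$$f_\infty=-T_qy_++(1-\tau_q^*)^{-1}y_-+(r_0+\tfrac12)y_0.$$
They satisfy the first two conditions in (4.1.5). Write $y_0=y'+\tilde x$, with $y'\perp\mathfrak l$ and $\tilde x$ in the span of the $\tilde x_j$. The contribution of $y'$ lies in $\mathfrak v\cap\mathfrak a^\perp$, because $r_0\tilde x_j=0$. The contribution of $\tilde x$ lies in $\mathfrak a+(\mathfrak n_1\times\mathfrak n_2)$. Thus $(f_0,f_\infty)\in\mathfrak w_q^\sharp$, and Proposition 2.4.1 applies at each such $q$. $\square$

Since $\tau$ preserves degrees, (4.1.4) depends only on $q$ and $z-w$.

### 4.2. Reduction to normal form

**Theorem 4.2.1.** *Suppose $r$ is trigonometric at $q^0$. Then its germ at $q^0$ is equivalent to that of a solution $r_{\mathfrak w}$ from Proposition 2.4.1. At every point of a dense open subset of a neighbourhood of $q^0$, its germ is equivalent to a germ of a solution (4.1.4).*

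*Proof.* After rescaling, $\Sigma^\circ=\operatorname{Spec}\mathbb C[u^{\pm1}]$ with $u=e^z$. Every form of $\mathfrak g\otimes\mathbb C[u^{\pm1}]$ is a twisted loop algebra [P]. So we may identify $\Gamma(\Sigma^\circ,\mathcal A)$ with some $\mathfrak L$, and then $W_{q^0}=W(\mathfrak w)$. All automorphisms of $\mathfrak L$ used below are $\mathbb C[u^{\pm1}]$-linear. They therefore extend to $\mathfrak g[[z]]$, and Theorem 2.2.2 applies to them.

*Step 1: the structure of $\mathfrak w$.* The projection $\mathfrak e$ of $\mathfrak w$ to $\mathfrak L_0$ lies in a lattice $\mathfrak o_0$ which is a subalgebra. The stabilizer of $\mathfrak o_0$ in the adjoint group over $\mathbb C((u))$ is bounded. By the Bruhat-Tits fixed point theorem [BT], it normalizes a parahoric subalgebra. This stabilizer contains $\exp(t\operatorname{ad}y)$ for $y\in\mathfrak o_0$ and $t\in\mathbb C$, and a parahoric subalgebra is its own normalizer. Hence $\mathfrak e$ lies in a parahoric subalgebra. Choose a minimal one, $\mathfrak p$.

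Since $\mathfrak e^\perp\times0\subset\mathfrak w^\perp=\mathfrak w$, we have $\mathfrak p^\perp\subset\mathfrak e^\perp\subset\mathfrak e$. The image $\bar{\mathfrak e}$ of $\mathfrak e$ in the reductive algebra $\mathfrak m=\mathfrak p/\mathfrak p^\perp$ is thus coisotropic. It lies in no proper parabolic subalgebra, so its algebraic hull is reductive [BoT]. On a Levi factor, $B$ is the restriction of the Killing form of $\mathfrak g$, so $B$ is nondegenerate on this hull. A coisotropic and nondegenerate subspace is the whole space. Hence the hull is $\mathfrak m$, and $\bar{\mathfrak e}\supset[\mathfrak m,\mathfrak m]$. In particular $\bar{\mathfrak e}^\perp$ is central.

The same argument at $u=\infty$ gives $\mathfrak p'$ and $\mathfrak m'$. The image of $\mathfrak w$ in $\mathfrak m\times\mathfrak m'$ meets each factor in central elements. Its derived algebra is therefore the graph of an isomorphism $\theta:[\mathfrak m,\mathfrak m]\to[\mathfrak m',\mathfrak m']$, which is an isometry by isotropy. As $\mathfrak w$ is orthogonal to this graph, its image is the sum of the graph and a Lagrangian subspace $V$ of the centre.

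*Step 2: the two parahorics are standard.* By the Birkhoff decomposition [PK], an automorphism of $\mathfrak L$ brings $\mathfrak p$ and $\mathfrak p'$ to the following form. There are points $v,v'$ of the standard apartment such that the real roots of $\mathfrak p$ are those with $\alpha(v)\ge0$, and the real roots of $\mathfrak p'$ are those with $\alpha(v')\le0$.

If $\alpha(v)>0>\alpha(v')$ for some real root $\alpha$, then $e_\alpha\in\mathfrak L\cap\mathfrak w$, contrary to (2.3.1). So no wall strictly separates $v$ from $v'$, and any closed alcove containing their midpoint contains both points. Using the affine Weyl group, we may take this to be the fundamental alcove. Then $\mathfrak p=\mathfrak p_1$, $\mathfrak p'=\mathfrak p_2$ and $\mathfrak w=\mathfrak w(\theta,V)$ for some $\Gamma_1,\Gamma_2$.

The algebra $\mathfrak q=\mathfrak L\cap(\mathfrak p_1\times\mathfrak p_2)$ is spanned by $\mathfrak h$, the negative root vectors of $\mathfrak s_1$ and the positive root vectors of $\mathfrak s_2$. It is the Lie algebra of a finite-dimensional connected algebraic group $Q$ of automorphisms of $\mathfrak L$. This group has a maximal torus $H$ with Lie algebra $\mathfrak h$. The subalgebra $\mathfrak l\subset\mathfrak q$ is toral, so after conjugation by $Q$ we have $\mathfrak l\subset\mathfrak h$.

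By Theorem 2.2.2, $r$ is equivalent to $r_{\mathfrak w}$. This proves the first assertion, and from now on we take $r=r_{\mathfrak w}$ and $q^0=0$.

*Step 3: $\theta_q$ is generically standard.* There is an isometry $\tau:\Gamma_1\to\Gamma_2$ such that $\theta$ lies in the irreducible variety $\mathcal Y=\tau\circ\operatorname{Int}(\mathfrak s_1)$. The group $Q$ acts on $\mathcal Y$ through its actions on the two Levi quotients, and it fixes $V$. The cotangent space of $\mathcal Y$ at $\theta$ is identified with $\operatorname{graph}\theta$ by the form on $\mathfrak D$.

Suppose a covector $\xi\in\operatorname{graph}\theta$ annihilates the $Q$-orbit. Then $\xi\in\mathfrak q^\perp=\mathfrak L+(\mathfrak n_1\times\mathfrak n_2)$, so
$$\xi\equiv y\pmod{\mathfrak n_1\times\mathfrak n_2}\qquad\text{with }y\in\mathfrak L\cap\mathfrak w(\theta,V).\tag{4.2.1}$$
We apply this twice.

First, for our given $\theta$ we have $y\in\mathfrak l$. If $\xi$ also annihilates the directions $\partial_j\theta_q$, then $y\perp\mathfrak a$, so $y=0$ and $\xi=0$. Thus the map $(k,q)\mapsto k\cdot\theta_q$ is a submersion at $(1,0)$.

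Second, take a point $\theta'=\tau\circ t$ with $t\in H$, and apply (4.2.1) to $\theta'$. The roots in $\Gamma_1$ are linearly independent on $\mathfrak h$. So $t$ can be chosen to multiply the root spaces of degree $j$ in $\mathfrak s_1$ by $\epsilon^j$, and for small $\epsilon$ the operator $1-\theta'$ is invertible on $\mathfrak n^+$. Conditions (4.1.5) for $\theta'$ then give $y^\pm=0$. If $\xi$ also annihilates the tangent space of $\tau\circ H$, then $y^0=0$ as well. So the map $Q\times H\to\mathcal Y$, $(k,t)\mapsto k\cdot(\tau\circ t)$, is dominant.

The image of the second map contains a dense open $Q$-invariant subset of $\mathcal Y$. By the first statement, $\theta_q$ belongs to this subset for all $q$ in a dense open subset of a neighbourhood of $0$.

*Step 4: the datum.* Fix such a $q$. After conjugating by $Q$, we have $W_q=W(\mathfrak w(\tau\circ t,V))$ with $t\in H$. Let $\mathfrak v$ be the sum of $V$ and the span of the pairs $(H_\alpha,H_{\tau\alpha})$. By (4.1.5), the intersection with $\mathfrak L$ is the sum of its parts in $\mathfrak n^\pm$ and $\mathfrak h$. The first two parts vanish by (2.3.1). Hence $1-\tau\circ t$ is invertible on $\mathfrak n^+$, and the conjugated $\mathfrak l$ is the intersection of $\mathfrak v$ with the diagonal.

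Choose dual elements $\tilde x_j\in\mathfrak h$ for this $\mathfrak l$, and let $\mathfrak a_0$ be the span of the pairs $(-\tilde x_j,\tilde x_j)$. The Lagrangian subspace $(\mathfrak v\cap\mathfrak a_0^\perp)\oplus\mathfrak a_0$ is complementary to the diagonal. It therefore equals $\{(r_0y-\frac12y,\ r_0y+\frac12y):y\in\mathfrak h\}$ for a skew $r_0$ with $r_0\tilde x_j=0$. Then (4.1.3) holds, and so does (4.1.2).

It remains to remove $t$. Conjugation by $e^b\in H$ and a shift by $q'$ together multiply the image of $e_\alpha$, for $\alpha\in\Gamma_1$, by
$$\exp\big((\tau\alpha-\alpha)(b)+\tfrac12(\alpha+\tau\alpha)(\tilde q')\big).$$
These linear forms in $(b,q')$ are independent. Indeed, a relation with coefficients $n_\alpha$ gives an element $\sum n_\alpha H_\alpha=\sum n_\alpha H_{\tau\alpha}$. It lies in $\mathfrak l$ and is orthogonal to the $\tilde x_j$, so it is zero. Hence $\tau\circ t$ is $H$-conjugate to some $\tau_{q'}$. Theorem 2.2.2 and Proposition 4.1.2 complete the proof. $\square$

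## 5. The elliptic r-matrices

### 5.1. The r-matrices and their Lagrangian subalgebras

Let $\sigma,\zeta$ be the Weierstrass functions of a lattice $\Lambda$, and write $\zeta(z+\omega)=\zeta(z)+\eta(\omega)$ for $\omega\in\Lambda$.

An *elliptic datum* is a lattice $\Lambda$ with a homomorphism $\gamma:\Lambda\to\operatorname{Aut}\mathfrak g$ which is diagonalizable, has eigenvalues of modulus one, and has an abelian fixed subalgebra $\mathfrak l$. Then $\mathfrak l$ is toral, and we identify it with $\mathfrak l^*$ by the Killing form. Decompose
$$\mathfrak g=\mathfrak l\oplus\bigoplus_{\chi\ne1,\ \alpha}\mathfrak g_{\chi,\alpha},\qquad\Omega=\Omega_{\mathfrak l}+\sum\Omega_{\chi,\alpha},\qquad\Omega_{\chi,\alpha}\in\mathfrak g_{\chi,\alpha}\otimes\mathfrak g_{\chi^{-1},-\alpha},$$
according to characters $\chi$ of $\Lambda$ and weights $\alpha$ of $\mathfrak l$. By the Legendre relation, $\chi(\omega)=e^{\mu\omega+\nu\eta(\omega)}$ for some $\mu,\nu\in\mathbb C$. Here $\nu\notin\Lambda$, because $\chi$ is unitary and nontrivial.

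**Proposition 5.1.1.** *The function*
$$r=\zeta(z-w)\,\Omega_{\mathfrak l}+\sum_{\chi\neq1,\ \alpha}e^{\mu(z-w)}\frac{\sigma(\nu+\alpha(q)+z-w)}{\sigma(\nu+\alpha(q))\,\sigma(z-w)}\,\Omega_{\chi,\alpha}\tag{5.1.1}$$
*is a dynamical r-matrix, regular at $q=0$. The algebra $W_q$ consists of the meromorphic functions $X:\mathbb C\to\mathfrak g$ with poles in $\Lambda$ and*
$$X(z+\omega)=\gamma(\omega)e^{\eta(\omega)\operatorname{ad}q}X(z).\tag{5.1.2}$$

*Proof.* As a function of $z-w$, the coefficient of $\Omega_{\chi,\alpha}$ has multipliers $\chi(\omega)e^{\eta(\omega)\alpha(q)}$ and a simple pole with residue one. These properties determine it. It follows that $r$ does not depend on the choice of $\mu,\nu$ and is skew-symmetric.

The functions satisfying (5.1.2) form a subalgebra $\mathcal W_q$, which is isotropic by the residue theorem. Take $c=\zeta$ and $\tilde x_j\in\mathfrak l$. The derivatives of $\zeta$ are elliptic functions, so condition (a) of Proposition 2.1.4 holds. Differentiating (5.1.2) with respect to $q_j$ gives condition (b). $\square$

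### 5.2. Reduction to normal form

**Theorem 5.2.1.** *If $r$ is elliptic at $q^0$, then its germ at $q^0$ is equivalent to the germ at $0$ of a solution (5.1.1).*

*Proof.* Here $W_{q^0}=\Gamma(\Sigma\setminus o,\mathcal A)$ and $\Gamma(\Sigma,\mathcal A)=\mathfrak l$. The Killing form shows that $\deg\mathcal A=0$.

Suppose $\mathcal A$ is not semistable. The part of positive slope in its Harder-Narasimhan filtration has a nonzero section, by the Riemann-Roch theorem. Tensor products of semistable bundles are semistable, so the bracket with this section strictly raises the filtration. The section is then nilpotent, contrary to (2.3.1).

So $\mathcal A$ is semistable, and its indecomposable summands have degree zero. By Weil's criterion [At], it has a holomorphic connection. Using an $\operatorname{Aut}\mathfrak g$-equivariant projection $\operatorname{End}\mathfrak g\to\operatorname{Der}\mathfrak g$, we obtain a connection which preserves the bracket. Thus the sections of $\mathcal A$ are the functions with $X(z+\omega)=\gamma(\omega)X(z)$, for a homomorphism $\gamma:\Lambda\to\operatorname{Aut}\mathfrak g$.

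The logarithm of the unipotent part of $\gamma(\omega)$ is a nilpotent element of $\mathfrak g$ fixed by $\gamma(\Lambda)$. It is a global section, so it vanishes by (2.3.1). Hence $\gamma$ is diagonalizable.

For each character $\chi$ occurring in $\gamma$ there is a unique $m_\chi\in\mathbb C$ with $|\chi(\omega)|=|e^{m_\chi\omega}|$ for all $\omega\in\Lambda$. These numbers are additive in $\chi$, so they define a derivation $D$ of $\mathfrak g$. Replacing $X$ by $e^{-zD}X$, we may assume that all the characters are unitary.

A nontrivial unitary flat line bundle has no sections. Hence $\mathfrak l$ is now the fixed subalgebra of $\gamma$, and $\gamma$ is an elliptic datum. Theorem 2.2.2 and Proposition 5.1.1 finish the proof. $\square$

## 6. The classification and the spin Calogero-Moser systems

### 6.1. The classification theorem

**Theorem 6.1.1.** *Let $\mathfrak g$ be a complex simple Lie algebra, $\mathfrak l$ a toral subalgebra, and $r$ a dynamical r-matrix for $(\mathfrak g,\mathfrak l)$ on a connected open set $U$. Exactly one of the following holds.*

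*(a) Near every point of $U$, $r$ is equivalent to a rational solution (3.1.1).*

*(b) Near every point of a dense open subset of $U$, $r$ is equivalent to a trigonometric solution (4.1.4).*

*(c) Near every point of $U$, $r$ is equivalent to an elliptic solution (5.1.1).*

*Conversely, every rational, trigonometric or elliptic datum gives a dynamical r-matrix.*

*Proof.* Theorem 2.3.1 assigns a type to each point of $U$. By Theorems 3.2.1, 4.2.1 and 5.2.1, near any point $r$ is equivalent to a solution from Proposition 2.4.1 or 5.1.1. For these solutions, the field generated by $(W_q,W_q)$ does not depend on $q$. The type is therefore locally constant, hence constant, and the three theorems give (a), (b) or (c). The converse is contained in Propositions 2.4.1, 4.1.2 and 5.1.1. $\square$

**Remark 6.1.2.** (a) If $\mathfrak l=0$, then $\tau$ has no cycles, by the proof of Proposition 4.1.2. In this case (4.1.4) is the formula of [BD].

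(b) For $G_2$, $F_4$ and $E_8$ the group $\operatorname{Aut}\mathfrak g$ is connected and simply connected, so two commuting semisimple automorphisms lie in a maximal torus. For these algebras an elliptic solution exists only when $\mathfrak l$ is a Cartan subalgebra, and it is then Felder's solution.

(c) If $\mathfrak l$ is a Cartan subalgebra of $\mathfrak g$, then $\mathfrak L$ is untwisted and (4.1.2) forces $\tau=\mathrm{id}$. The set $\Gamma_1$ may be any proper subset of the affine diagram. The trigonometric r-matrices of [L] correspond to subsets of the finite diagram, and these do not give all solutions.

For example, let $\mathfrak g=G_2$, and let $\Gamma_1$ consist of the two long simple roots of the affine diagram. After a gauge transformation $e^{z\operatorname{ad}b}$ with $b\in\mathfrak h$ and a rescaling, (4.1.4) becomes
$$\cot z\;\Omega_{\mathfrak h}+\sum_{\alpha\text{ long}}\big(\cot z+\cot\alpha(q)\big)e_\alpha\otimes e_{-\alpha}+\sum_{\alpha\text{ short}}\frac{e^{i\epsilon_\alpha z/3}}{\sin z}\,e_\alpha\otimes e_{-\alpha}.$$
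Here $z$ stands for $z-w$, and $\epsilon_\alpha$ equals $+1$ on one triple of short roots with sum zero and $-1$ on the other. The algebra $\mathfrak s_1$ is the derived algebra of $\mathfrak e/\mathfrak e^\perp$, so its type is an invariant of equivalence. In this example it is $A_2$, which is not the type of a Levi subalgebra of $G_2$.

### 6.2. Non-abelian subalgebras

Now let $\mathfrak l$ be any subalgebra which is reductive in $\mathfrak g$. In Definition 2.1.1 we replace invariance by equivariance: $[x\otimes1+1\otimes x,r]$ is the derivative of $r$ along the coadjoint vector field of $x\in\mathfrak l$.

Let $q^0\in\mathfrak l^*$ be regular semisimple. Such points are dense. Its stabilizer $\mathfrak t$ is a Cartan subalgebra of $\mathfrak l$ and is toral in $\mathfrak g$. We embed $\mathfrak t^*$ in $\mathfrak l^*$ by the root decomposition, choose root vectors $e_\alpha$ of $\mathfrak l$, and put
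$$\rho_{\mathfrak l}(q)=\sum_\alpha\frac{e_\alpha\otimes e_{-\alpha}}{q([e_\alpha,e_{-\alpha}])}.$$
This solves (2.1.3) for $\mathfrak t$ [EV]. The following reduction is also found in [EV], and we recall the argument.

**Proposition 6.2.1.** *The map $r\mapsto r|_{\mathfrak t^*}+\rho_{\mathfrak l}$ is a bijection between germs at $q^0$ of dynamical r-matrices for $(\mathfrak g,\mathfrak l)$ and for $(\mathfrak g,\mathfrak t)$.*

*Proof.* The space $\mathfrak t^*$ is a slice for the coadjoint action at $q^0$. So equivariant germs on $\mathfrak l^*$ correspond to $\mathfrak t$-invariant germs on $\mathfrak t^*$, and it suffices to test (2.1.3) on $\mathfrak t^*$. There, equivariance gives
$$\frac{\partial r}{\partial q(e_{-\alpha})}=-\frac{[e_\alpha\otimes1+1\otimes e_\alpha,r]}{q([e_\alpha,e_{-\alpha}])}.$$
The derivative terms of (2.1.3) in the root directions therefore equal the cyclic sum of $[\rho_{\mathfrak l}^{12}+\rho_{\mathfrak l}^{13},r^{23}]$. These are exactly the mixed terms in the equation for $r+\rho_{\mathfrak l}$. $\square$

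Theorem 6.1.1 thus classifies the solutions for all subalgebras reductive in $\mathfrak g$. Other subalgebras are not treated here.

### 6.3. Lax operators and factorization

Let $\mathfrak l$ be toral again. On the zero level of the momentum map, the Lax operators of the spin Calogero-Moser system of $r$ are
$$L(z)=p+r_\xi(q;z,0),\qquad p\in\mathfrak l,\quad\xi\in\mathfrak g,\quad(\xi,\mathfrak l)=0.$$
These are precisely the elements of $W_q$ with at most a simple pole. By Theorem 2.3.1, $L$ is always a meromorphic section of $\mathcal A$, and its spectral invariants are rational functions on $\Sigma$. The equations of motion [L, (2.3.6)] read
$$\dot q_i=\langle M,x_i\rangle,\qquad\dot L=[M_-,L],\qquad M=L/z,\tag{6.3.1}$$
where $M_-$ is the component of $M$ in $C_q$.

In [L], the trigonometric factorization problem is reduced to a finite-dimensional one. Such a reduction exists for every trigonometric datum.

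**Proposition 6.3.1.** *Let $r$ be given by (4.1.4), and let $(q(t),L(t))$ solve (6.3.1). Let $L_0\in\mathfrak m_1$ and $L_\infty\in\mathfrak m_2$ be the Levi components of the two expansions of the initial Lax operator $L^0$. There is a curve $k(t)$ in the finite-dimensional group $Q$, with $k(0)=1$, such that*
$$e^{t\operatorname{ad}L_\infty/2}\;\tau_{q(0)}\;e^{t\operatorname{ad}L_0/2}=k(t)\cdot\tau_{q(t)},\qquad L(t)=k(t)^{-1}L^0.$$

*Proof.* The loops $cL$ and $M$ have the same polar part, so $N=cL-M_-$ belongs to $\mathfrak L$. We have $M_-\in W_q+\sum\dot q_ja_j$, and therefore
$$\bar N+\sum\dot q_j\bar a_j\equiv\overline{cL}\pmod{\mathfrak w_q}.$$
In particular $N\in\mathfrak q$. Also $\dot L=[L,N]$. Solve $\dot k=k\operatorname{ad}N$ with $k(0)=1$. Then $kL$ is constant. By the congruence, the subalgebra $k(t)\mathfrak w_{q(t)}$ moves by the constant generator $\operatorname{ad}\overline{cL^0}$. Modulo $\mathfrak n_1\times\mathfrak n_2$, this generator is $\operatorname{ad}(-L_0/2,L_\infty/2)$, which gives the formula. $\square$

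When $\tau=\mathrm{id}$ and $\Gamma_1$ lies in the finite diagram, this is the diagonalization problem (4.2.18) of [L].
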